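\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\pt{\partial}
\def\la{\langle}
\def\ra{\rangle}
\def\w{\mathsf w}
\def\OO{\mathcal O}
\def\vt{\vartheta}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{Helmholtz--Kirchhoff Point Vortices from the Boltzmann Equation down to the Sonic Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the Helmholtz--Kirchhoff system from the hard-sphere Boltzmann equation, on any time interval without collision and with no relation between the Mach number $\eps$ and the inverse Reynolds number $\kappa$. The cores may have any small radius $\sigma\ge\max\{C\eps,\kappa^{1/q}\}$, with $q$ large. The restriction $\sigma\ge C\eps$ is optimal up to the constant. At this scale the gas in the cores is compressible and stays at a fixed distance from the global Maxwellian. The solutions are stable under polynomially small perturbations, and the same results hold for the compressible Euler equations. The main point of the proof is that inviscid damping in the cores overcomes the instability caused by the emission of sound.
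\end{abstract}

\tableofcontents

\section{Introduction}
Hilbert's sixth problem includes the task of recovering the laws of fluid motion from kinetic theory. This paper concerns one of the most singular of those laws, the motion of point vortices. We start from the Boltzmann equation
\begin{equation}\label{BE}
\eps\pt_tF+v\cdot\nabla_xF=\frac1{\eps\kappa}Q(F,F),\qquad x\in\R^2,\quad v\in\R^3,
\end{equation}
where $Q$ is the symmetric hard-sphere collision operator. It vanishes on the Maxwellians
\[
\mathcal M(\rho,u,\theta)=\frac{\rho}{(2\pi\theta)^{3/2}}e^{-\frac{|v-u|^2}{2\theta}},\qquad \mu=\mathcal M(1,0,1).
\]
When $\kappa\to0$ with $\eps$ fixed, one expects $F\approx\mathcal M(\rho,\eps u,\theta)$, where
\begin{equation}\label{CE}
D\rho+\rho\dv u=0,\qquad \eps^2\rho Du+\nabla(\rho\theta)=0,\qquad D\theta+\tfrac23\theta\dv u=0,\qquad D=\pt_t+u\cdot\nabla.
\end{equation}
When $\eps\to0$ as well, $u$ should solve the incompressible Euler equations. For smooth flows these limits are proved in \cite{Caf} and \cite{SR}; see \cite{BGL,GSR} for the viscous case.

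In an incompressible fluid, vorticity concentrated near points $z_i$, with circulations $\alpha_i\neq0$, follows the Helmholtz--Kirchhoff system
\begin{equation}\label{HK}
z_i'=\sum_{j\ne i}\alpha_jK_B(z_i-z_j),\qquad K_B(x)=\frac{x^\perp}{2\pi|x|^2},\qquad 1\le i\le N,
\end{equation}
as long as
\begin{equation}\label{gap}
\min_{i\ne j}|z_i(t)-z_j(t)|\ge d_T>0,\qquad 0\le t\le T.
\end{equation}
See \cite{MP,DDMW} for the Euler equations and \cite{Gal,Ng} for the Navier--Stokes equations. Kim and Nguyen \cite{KN} obtained \eqref{HK} from \eqref{BE}, with cores of radius $\sigma\sim\sqrt\kappa$, under the condition
\[
\eps\exp\exp\exp\big(C_0\exp(\kappa^{-1})\big)\le1.
\]
Other rough Euler flows were reached by Kim and La \cite{KL} and by Bae and Kim \cite{BK}. The latter allow $\kappa$ to be a power of $\eps$. However, their limits contain no Dirac masses, and their bounds are triply exponential in the maximum of the initial vorticity, which is $\sigma^{-2}$ for a concentrated vortex.

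The Mach number inside a core is not $\eps$ but
\[
m=\eps/\sigma .
\]
In the works above it has to be extremely small. A gas, on the other hand, admits vortices with $m$ of order one, and the natural question is whether these obey \eqref{HK}. For the Gross--Pitaevskii equation, whose cores have exactly this size, the answer is known \cite{CJ,LX}, and it rests on the fact that the vortices minimize energy. A classical vortex has no such property. In fact Broadbent and Moore \cite{BM} found that the Rankine vortex is unstable at small positive Mach number, because it radiates sound. We show that \eqref{HK} nevertheless holds for a class of smooth cores, for all $m$ below a fixed constant. To our knowledge this is new even for \eqref{CE}.

\subsection{Main results}
Fix a smooth radial function $W$ on $\R^2$ with integral $1$, and put
\[
U=K_B\star W=\Omega(r)y^\perp,\qquad h(y)=-\int_{r}^\infty\Omega(r')^2r'\,dr',\qquad r=|y|.
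\]
We assume that
\begin{equation}\label{prof}
W=0\ \text{for } r\ge1,\qquad W'<0\ \text{on }(0,1),\qquad W''(0)<0,\qquad \int_0^1\frac{|W'(r)|\,dr}{\Omega(r)-\Omega(1)}<4 .
\end{equation}
For $z\in\R^{2N}$, let $\mathcal M_z=\mathcal M(\theta_z^{3/2},\eps u_z,\theta_z)$, where
\[
u_z=\sum_i\frac{\alpha_i}\sigma U\Big(\frac{x-z_i}\sigma\Big),\qquad
\theta_z=1+\frac{2\eps^2}{5\sigma^2}\sum_i\alpha_i^2\,h\Big(\frac{x-z_i}\sigma\Big).
\]
When $N=1$ these fields form a steady solution of \eqref{CE}.

\begin{theorem}\label{main}
There is $m_0>0$, depending only on $W$ and $\alpha_1,\dots,\alpha_N$, with the following property. For every solution of \eqref{HK}--\eqref{gap} there are $q,C_*,\sigma_0>0$ such that, whenever
\begin{equation}\label{range}
0<\sigma\le\sigma_0,\qquad 0<\eps\le m_0\sigma,\qquad 0<\kappa\le\sigma^q,
\end{equation}
there are a local Maxwellian $\mathcal M^{\rm in}$ and curves $z_i^\sigma$, independent of $\kappa$ and with $|z_i^\sigma-z_i|\le C_*\sigma$, for which the following holds. If $F_0\ge0$ and
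\begin{equation}\label{data}
\|\mu^{-1/2}(F_0-\mathcal M^{\rm in})\|_{H^{10}_xL^2_v}\le\eps\sigma^q,
\end{equation}
then \eqref{BE} has a solution $F\ge0$ with datum $F_0$ and $\mu^{-1/2}(F-\mathcal M^{\rm in})\in C([0,T];H^{10}_xL^2_v)$, and
\begin{equation}\label{concl}
\sup_{0\le t\le T,\ x\in\R^2}\big\|\mu^{-1/2}\big(F-\mathcal M_{z^\sigma(t)}\big)\big\|_{L^2_v}\le C_*\eps\sigma .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Let $\eps,\kappa\to0$ in an arbitrary way, and take $\sigma=\max\{\eps/m_0,\kappa^{1/q}\}$. Wherever $d(t,x)=\min_i|x-z_i(t)|\ge C_*\sigma$, the solutions above satisfy
\[
\Big\|\frac{F-\mu}{\eps\sqrt\mu}-\sqrt\mu\,v\cdot\sum_i\alpha_iK_B(x-z_i(t))\Big\|_{L^2_v}\le C_*\big(\eps+\kappa^{1/q}\big)\big(1+d(t,x)^{-2}\big).
\]
\end{corollary}

\begin{theorem}\label{vort}
Let $\eps u$ be the bulk velocity of the solution in Theorem \ref{main}. For every disc $B$ of radius one and $0\le t\le T$,
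\begin{equation}\label{vortest}
\Big\|\curl u-\sum_i\frac{\alpha_i}{\sigma^2}W\Big(\frac{\cdot-z_i^\sigma(t)}\sigma\Big)\Big\|_{L^1(B)}\le C_*\sigma^2 .
\end{equation}
In particular $\curl u\rightharpoonup\sum_i\alpha_i\delta_{z_i(t)}$ as $\sigma\to0$.
\end{theorem}

\begin{theorem}\label{euler}
Let $\sigma\le\sigma_0$ and $\eps\le m_0\sigma$. Suppose that the initial fields $(\rho,\eps u,\theta)$ are within $\eps\sigma^q$ of those of $\mathcal M^{\rm in}$ in $H^{10}$. Then \eqref{CE} has a classical solution on $[0,T]$. It satisfies \eqref{vortest}, and $F=\mathcal M(\rho,\eps u,\theta)$ satisfies \eqref{concl}.
\end{theorem}

\begin{remark}
The condition $\eps\le m_0\sigma$ is optimal up to the value of $m_0$. Outside its core, a steady isentropic vortex of circulation $\alpha$ has temperature $1-\eps^2\alpha^2/(20\pi^2|x|^2)$, and this must be positive. For $\eps=m_0\sigma$, the density and temperature in the cores differ from $1$ by an amount that does not tend to zero.
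\end{remark}

\begin{remark}
The last condition in \eqref{prof} rules out undamped Kelvin modes. It holds for truncated Gaussians $W=c\,e^{-R^2r^2}\chi_0(r)$ with $R$ large, where $\chi_0$ is smooth, nonincreasing, equal to $1$ on $[0,\frac12]$ and positive exactly on $[0,1)$. Indeed, as $R\to\infty$ the integral over $[\frac12,1]$ is exponentially small, and the rest tends to $\int_0^\infty\frac{2y}{e^y-1}dy=\frac{\pi^2}3<4$ by dominated convergence.
\end{remark}

\begin{remark}
The data are well prepared, and $q$ is large and depends on the trajectory. The cores are therefore wider than the viscous length $\sqrt\kappa$. We do not describe the Lamb--Oseen cores of \cite{KN}, and our bounds are pointwise in $x$ but in $L^2$ with respect to $v$.
\end{remark}

\subsection{Difficulties and main ideas}
After the change of variables $x\to\sigma x$, $t\to\sigma^2t$, equation \eqref{BE} becomes
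\begin{equation}\label{BEm}
m\pt_tF+v\cdot\nabla_xF=\frac1{m\kappa}Q(F,F),\qquad 0\le t\le T\sigma^{-2}.
\end{equation}
The cores now have radius $1$ and lie at distance $\sigma^{-1}$ from each other. We use these variables from here on. There are two main difficulties.
\begin{itemize}
\item Since $m$ need not tend to zero, one cannot expand around an incompressible flow. An approximate solution has to include the deformation of the compressible cores and the sound field, which extends to distance $1/(m\sigma^2)$.
\item The usual energy estimate loses a factor $e^{C/\sigma^2}$, and by \cite{BM} a loss of this type is to be expected for some cores. We can afford only a power of $\sigma$.
\end{itemize}
For the first, we use an inner--outer iteration in the spirit of \cite{DDMW}, with a wave equation as the outer problem. Counterterms, as in KAM theory, remove the solvability conditions.

For the second, we estimate the remainder in $L^2$ in time. Let $\mathcal S$ be the size of its vortical part, after the translations of the cores have been removed, and let $\mathcal A$ be the local size of its acoustic part. Up to small errors, we prove
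\[
\mathcal A\le Cm\,\mathcal S\quad\text{(sound leaves the cores)},\qquad \mathcal S\le C\mathcal A\quad\text{(inviscid damping)},
\]
with $C$ independent of the length of the time interval. The two inequalities close for small fixed $m$.

That critical layers can suppress radiative instability is known in physics \cite{SM,smooth}. Inviscid damping was proved for incompressible vortices in \cite{BCV,IJ}, and for compressible shear flows in \cite{LZZ}; we give a direct proof of the forced estimate that we need. Our acoustic estimate adapts the frequency-localized Morawetz multipliers of \cite{MT} to several moving centers. On the kinetic side we use the macro--micro decomposition of \cite{LYY}, as in \cite{BK}, and no Hilbert expansion.

\subsection{Organization of the paper}
Section \ref{fluid} constructs an approximate Euler solution and proves its stability, allowing for small viscous terms. Section \ref{kin} reduces \eqref{BEm} to that setting and proves the main theorems. Three linear lemmas are in the Appendix.

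Constants $c,C$ depend only on $W$ and the $\alpha_i$, while $C_*$ may also depend on the trajectory. We always assume $m\le m_0$, with $m_0$ small in terms of the constants $C$ only, and $\sigma$ small. The radial cutoff $\chi$ equals $1$ on $B_1$ and vanishes outside $B_2$. The polar angle is $\vt$, the Leray projector is $\mathbb P$, and $\mathbb Q=I-\mathbb P$.

\section{Construction of the fluid solutions}\label{fluid}
For a gas with density $\rho$, bulk velocity $m(u,u_3)$ and temperature $\theta$, define $p$ and $s$ by
\[
(\rho\theta)^{2/5}=1+\tfrac25mp,\qquad \theta(\rho\theta)^{-2/5}=1+ms,
\]
and let $Y=(p,u,s,u_3)$, $c_1=\frac53+\frac23mp$ and $c_2=1+ms$. We study the system
\begin{equation}\label{NS}
\begin{aligned}
Dp+\frac{c_1}m\dv u&=\nu_1\Delta p+r_1,& Ds&=\nu_3\Delta s+r_3,\\
Du+\frac{c_2}m\nabla p&=\nu_1\nabla\dv u+\nu_2\nabla^\perp\curl u+r_2,\qquad& Du_3&=\nu_2\Delta u_3+r_4,
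\end{aligned}
\end{equation}
where each $\nu_k$ is $\kappa$ times a fixed smooth positive function of $mY$. For $\kappa=0$ and $r=0$ this is the Euler system. If also $s=u_3=0$, it can be written
\begin{equation}\label{isen}
m^{-1}\big(\pt_t\varrho+\dv(\varrho u)\big)=0,\qquad Du+m^{-1}\nabla p=0,\qquad \varrho=\mathsf R(mp),\quad \mathsf R(x)=(1+\tfrac25x)^{3/2}.
\end{equation}
The $i$th isolated vortex is the steady solution $(p,u)=(mh_i,U_i)$, where
\[
(W_i,U_i,\Omega_i)=\alpha_i(W,U,\Omega),\qquad h_i=\alpha_i^2h,\qquad \varrho_i=\mathsf R(m^2h_i).
\]
Given centers $x_i$, these functions are evaluated at $y=x-x_i$. We put
\[
\w=\big(1+\min_i|x-x_i|\big)^{-1},\qquad d=d_T/8,\qquad \chi_i=\chi(\sigma(x-x_i)/d),
\]
and write $f=\OO(\beta)$ if $|\nabla^jf|\lesssim\beta\w^j$ for each $j$, uniformly in $m$ and $\sigma$. The pull-back of a density by a map $\Phi$ is $\Phi^*f=(f\circ\Phi)\det\nabla\Phi$.

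\begin{proposition}\label{app}
For each $M\ge3$ and $\sigma\le\sigma_0(M)$ there are centers $x_i(t)$ and a smooth $\bar Y=(\bar p,\bar u,0,0)$ on $[0,T\sigma^{-2}]$, which solves \eqref{isen} up to an error of $H^4$ norm at most $\sigma^M$ and has the following properties.
\begin{enumerate}
\item[(a)] $|\sigma x_i(t)-z_i(\sigma^2t)|+|\dot x_i|\le C_*\sigma$, and $(\bar p,\bar u)=\sum_i(mh_i,U_i)+\OO(\min\{\sigma^2,\sigma\w\})$.
\item[(b)] For $|y|\le2d/\sigma$, the field $\mathsf V_i(t,y)=\bar u(t,x_i+y)-\dot x_i$ satisfies $\mathsf V_i-U_i=\OO(\sigma^2\la y\ra)$ and $\pt_t\mathsf V_i=\OO(\sigma^4\la y\ra)$.
\item[(c)] On $\bar B_3$ there are maps $\Phi_i=x_i+y+\OO(\sigma^2)$ and radial functions $e_i^\vt=\OO(\sigma^2)$ such that $\bar\omega:=\curl\bar u=\sum_i\bar\omega_i$, where $\bar\omega_i$ is the push-forward of $W_i$ by $\Phi_i$. With $\bar\varrho=\mathsf R(m\bar p)$,
\[
\big\|\pt_t\Phi_i+(\Omega_i+e_i^\vt)\pt_\vt\Phi_i-\bar u\circ\Phi_i\big\|_{C^4(\bar B_3)}+\|\Phi_i^*\bar\varrho-\varrho_i\|_{C^4(\bar B_3)}\le\sigma^M .
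\]
\end{enumerate}
The constants in (a)--(c) that involve at most twelve derivatives do not depend on $M$.
\end{proposition}

Note that (a) gives $|\nabla^j\bar Y|\le C\w^{1+j}$ for $j\le12$. The main result of this section is the following stability estimate.

\begin{theorem}\label{stab}
There are $\tau_0,A>0$, independent of $M$, with the following property. Let $I=[t_0,t_1]\subset[0,T\sigma^{-2}]$ have length at most $\tau_0\sigma^{-2}$. Let $Y=\bar Y+Y_R$ solve \eqref{NS} on $I$, with $\kappa\ge0$, $Y_R\in C(I;H^5)$ and
\begin{equation}\label{hyp}
X:=\sup_I\|Y_R\|_{H^3}\le1,\qquad \|r\|_{L^2H^3}+\kappa\big(1+\|\nabla Y\|_{L^\infty H^3}\big)\le\sigma^{2M}.
\end{equation}
Then $X\le\sigma^{-A}\mathcal B$, where $\mathcal B=\|Y_R(t_0)\|_{H^3}+X^{3/2}+\sigma^M$.
\end{theorem}

\subsection{Next order approximations}
In this subsection we prove Proposition \ref{app}. Let $Z(\tau,\mathsf z)$ be the flow of \eqref{HK}, for $\tau\in[0,T]$ and $\mathsf z$ in a small closed ball around $z(0)$. Put $x_i=Z_i/\sigma$ and $\Lambda=1/(m\sigma^2)$. The unknowns are functions of the parameters $(\tau,\mathsf z)$. They are vectors $b_i\in\R^2$, a potential $\varphi(x)$, and vector fields
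\[
\xi_i(y),\qquad e_i(y)=e_i^\vt(r)y^\perp+e_i^r(r)y,\qquad y\in\bar B_3 .
\]
The role of the time derivative is played by the vector field
\begin{equation}\label{dt}
\pt_t=\sigma^2\pt_\tau+\sigma\big((\pt_{\mathsf z}Z)^{-1}b\big)\cdot\pt_{\mathsf z},\qquad\text{so that}\quad \dot x_i=\sigma\pt_\tau Z_i+b_i .
\end{equation}
For a parameter derivative $\pt$, let $\tilde\pt=\pt+\sum_i\chi_i\,\pt x_i\cdot\nabla$. This is the derivative at fixed $y$ near a vortex, and at fixed $x$ far away. In this subsection, $\OO$ bounds are required for all $\tilde\pt$ derivatives too. A tuple $(\xi,e,b,\varphi)$ has \emph{order $k$} if
\[
\xi,e,b=\OO(\sigma^k),\qquad \varphi=\OO(\sigma^k\Lambda^{1/2}),\qquad\nabla\varphi=\OO(\sigma^k\w^{1/2}),
\]
and $\varphi$ is supported in $|x|\le R\Lambda$ for some fixed $R$. In such a ball $\Lambda^{-1}\lesssim\w$.

To a tuple of order $2$ we associate the maps $\Phi_i=x_i+y+\xi_i$, the push-forwards $\bar\omega_i$ of $W_i$, their sum $\bar\omega$, and
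\[
\bar u=K_B\star\bar\omega+\nabla\phi_c+m\nabla\varphi,\qquad
\phi_c=-\frac{1-\chi(x/\Lambda)}{2\pi}\int\arg\Big(\frac{x-x'}x\Big)\bar\omega(x')\,dx' .
\]
Here points are read as complex numbers. Define $u^L$ near the cores by $u^L\circ\Phi_i=\pt_t\Phi_i+(\Omega_i+e_i^\vt)\pt_\vt\Phi_i$, and set
\[
\bar h=-\pt_t(\phi_c+m\varphi)-\tfrac12|\bar u|^2-\Delta^{-1}\dv\big(\bar\omega\,(u^L)^\perp\big),\qquad \bar p=m\bar h,\qquad \bar D=\pt_t+\bar u\cdot\nabla.
\]
By construction $\pt_t\bar\omega+\dv(\bar\omega u^L)=0$. Hence $\pt_tK_B\star\bar\omega=-\mathbb P(\bar\omega(u^L)^\perp)$, and
\begin{equation}\label{mom}
\bar D\bar u+\nabla\bar h=\bar\omega\,(\bar u-u^L)^\perp .
\end{equation}
We also record that
\begin{equation}\label{G}
\bar\omega_i(u^L)^\perp=\bar\omega_i(\pt_t\Phi_i\circ\Phi_i^{-1})^\perp+\nabla(G_i\circ\Phi_i^{-1}),\qquad G_i=\int_r^\infty(\Omega_i+e_i^\vt)W_i\,r'dr' .
\end{equation}
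With $\la\cdot\ra_\vt$ denoting the angular average, the errors are
\begin{align*}
E^1_i&=\pt_t\Phi_i+(U_i+e_i)\cdot\nabla\Phi_i-\bar u\circ\Phi_i,\qquad E_i^3=\la\Phi_i^*\bar\varrho\ra_\vt-\varrho_i,\\
E^2&=m^{-1}\big(\pt_t\bar\varrho+\dv(\bar\varrho\bar u)\big)=\bar\varrho\,(\Delta\varphi+m^{-1}\Delta\phi_c)+m\mathsf R'(m^2\bar h)\bar D\bar h .
\end{align*}
For large $|x|/\Lambda$ we have $\bar u=(\sum\alpha_i)K_B$ and, by \eqref{mom}, $\bar h=-\frac12|\bar u|^2$. Thus $E^2$ vanishes there. We say that the errors have \emph{order $k$} if $E^1,E^3=\OO(\sigma^k)$ and $E^2=\OO(\sigma^k\w^{3/2})$.

We first linearize the errors at one isolated vortex at rest, neglecting parameter derivatives. Dropping the index $i$ and writing $[U,\xi]=U\cdot\nabla\xi-\xi\cdot\nabla U$, we get
\begin{equation}\label{lin}
\begin{aligned}
b+[U,\xi]+e-\hat u&=f^1&&\text{on }\bar B_3,\\
m^{-1}\dv\big(\varrho(\hat u-b)+\hat\varrho U\big)&=f^2&&\text{on }\R^2,\\
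\la\hat\varrho+\dv(\varrho\xi)\ra_\vt&=f^3&&\text{on }\bar B_3 .
\end{aligned}
\end{equation}
Here $\hat\omega=-\dv(W\xi)$, $\hat u=K_B\star\hat\omega+m\nabla\varphi$, $\hat\varrho=m^2\mathsf R'(m^2h)\hat h$ and, by \eqref{G},
\[
\hat h=U\cdot(b-\hat u)-\Omega W\,y\cdot\xi-\int_r^\infty e^\vt W\,r'dr' .
\]

\begin{lemma}\label{inner}
System \eqref{lin} has a linear solution operator with the following bounds, uniform in $m$. Suppose that $f^1$ and the radial function $f^3$ are bounded in $C^\infty(\bar B_3)$, and $|\nabla^jf^2|\lesssim\la y\ra^{-3/2-j}$ for all $j$. Then $b,\xi,e$ are bounded in $C^\infty(\bar B_3)$, and
\[
|\nabla^j\varphi|\lesssim\la y\ra^{1/2-j},\qquad |\nabla^j(\Delta\varphi-f^2)|\lesssim\la y\ra^{-3-j}.
\]
\end{lemma}

\begin{proof}
We first take $\xi,e,f^1\in C^{1,1/2}$, $f^2,f^3\in C^{0,1/2}$ and $\varphi\in C^{2,1/2}$, with the stated weights at infinity. In these spaces \eqref{lin} differs from its value at $m=0$ by an operator of norm at most $Cm$. So it suffices to solve it at $m=0$. The second equation is then $\Delta\varphi=f^2$, which we solve with the kernel $\frac1{2\pi}\log(|y-y'|/|y'|)$.

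Split the other two equations into their rotation-invariant part and the rest. For the invariant part, take $\xi$ parallel to $y$ with $\dv\xi=f^3$, and let the first equation define $e$. For the rest, note that
\[
[U,\xi]=\Omega[y^\perp,\xi]-(\xi\cdot\nabla\Omega)y^\perp .
\]
The first term is inverted by an integral over rotations. The second is nilpotent and commutes with the first. So $[U,\cdot]$ has an inverse $\mathcal J$, bounded on each H\"older space, and $\mathcal J\nabla^\perp\psi=\nabla^\perp(\Omega^{-1}\pt_\vt^{-1}\psi)$. Write $\hat u=\nabla^\perp\psi$ and $b=\nabla^\perp\psi_b$ with $\psi_b$ linear. Then $\xi=\mathcal J(f^1-b+\hat u)$, and it remains to solve
\[
\Delta\psi-\frac{W'}{r\Omega}\psi=-\dv(W\mathcal Jf^1)-\frac{W'}{r\Omega}\psi_b .
\]
On nonradial functions in $\dot H^1$ the left side is a symmetric Fredholm operator. Its kernel is spanned by $\Omega y_1,\Omega y_2$, by \eqref{gs} with $c=0$. Since $\int\frac{W'}{r\Omega}\psi_b\,\Omega y=-\alpha_i\nabla\psi_b$, exactly one choice of $b$ makes the equation solvable. Schauder estimates give the required bounds.

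For higher regularity, apply $\dv(\varrho\,\cdot)$ to the first equation and use the second:
\[
\Omega\pt_\vt\big(\hat\varrho+\dv(\varrho\xi)\big)+\dv(\varrho e)=\dv(\varrho f^1)+mf^2 .
\]
The term $\dv(\varrho e)$ is radial. Together with the third equation, this shows that $\hat\varrho+\dv(\varrho\xi)$ is smooth. Suppose that $\xi,e,\hat u\in C^{j,1/2}$. Then $\hat\omega=-\varrho\xi\cdot\nabla(W/\varrho)-(W/\varrho)\dv(\varrho\xi)$ is in $C^{j,1/2}$, and so is $U\cdot\nabla(y\cdot\xi)=y\cdot[U,\xi]$. The second equation is therefore a uniformly elliptic equation for $\varphi$ with right side in $C^{j,1/2}$. Scaled Schauder estimates give $\varphi\in C^{j+2,1/2}$ with the stated weight. Hence $\hat u$, then $\xi$, then $e$ gain one derivative. The bound on $\Delta\varphi-f^2$ follows from the equation, because $\hat h=O(\la y\ra^{-1})$.
\end{proof}

\begin{lemma}\label{step}
The errors of the zero tuple have order $2$. If a tuple of order $2$ has errors of order $k\ge2$, then one can add a tuple of order $k$ so that the errors have order $k+\frac14$.
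\end{lemma}

\begin{proof}
\textbf{Step 1: the zero tuple.} Here $\phi_c=\OO(\sigma^{-1}\w)$, and $\Delta\phi_c$ is supported in $|x|\sim\Lambda$, so $m^{-1}\Delta\phi_c=\OO(\sigma^2\w^{3/2})$. By \eqref{HK}, $\sum_{j\ne i}U_j-\dot x_i=\OO(\sigma^2\la y\ra)$ on the support of $\chi_i$. This bounds $E^1$ and gives $\bar Dh_i=\OO(\sigma^2\w^2)$. With \eqref{G} it also gives
\[
\bar h-\sum h_i=-\pt_t\phi_c+\sum\dot x_i\cdot U_i-\tfrac12\Big(|\bar u|^2-\sum|U_i|^2\Big)=\OO(\min\{\sigma^2,\sigma\w\}),
\]
which bounds $E^3$. For every tuple of order $2$ we have
\begin{equation}\label{mD}
m\bar Df=\Lambda^{-1}\tilde\pt_\tau f+\OO\big((\sigma\Lambda^{-1}+\w^2)\beta\big)\qquad\text{if }f=\OO(\beta).
\end{equation}
Since $\Lambda^{-1}\lesssim\sigma\w^{1/2}$ on the support of $E^2$, the bound on $E^2$ follows.

\textbf{Step 2: the correction.} Using the cutoffs $\chi_2,\dots,\chi_N$ and $1-\sum_{i\ge2}\chi_i$, write $E^2=\sum E_i^2$ with $E_i^2$ of size $\sigma^k\la x-x_i\ra^{-3/2}$. Apply Lemma \ref{inner} to $-(E^1_i,E^2_i,E^3_i)$. It commutes with parameter derivatives at fixed $y$, and it gives the increments $\delta\xi_i,\delta e_i,\delta b_i$ and potentials $\varphi_i$. Let $\chi_R=\chi(x/R\Lambda)$ equal $1$ on the support of $E^2$, and put
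\[
\Box=\Delta-\tfrac35\Lambda^{-2}\pt_\tau^2,\qquad \varphi^{\rm in}=\chi_R\sum\varphi_i,\qquad
g=\big(1-\chi(\sigma^{3/2}x)\big)\Big(\Box\varphi^{\rm in}-\chi_R\sum\Delta\varphi_i\Big).
\]
Then $g=\OO(\sigma^k\Lambda^{-3/2})$. Extend $g$ to $\tau\ge-1$ with the same bounds, vanishing near $\tau=-1$, and solve $\Box\varphi^{\rm out}=-g$ with zero data.

In the variable $\hat x=x/\Lambda$, the function $\sigma^{-k}\Lambda^{-1/2}\varphi^{\rm out}$ solves a fixed wave equation. The source has bounded support and is bounded with all parameter derivatives. So the solution has bounded support, and all its parameter derivatives are bounded in $H^1$. By the equation they are bounded in $W^{2,4}\subset C^1$. Interior elliptic estimates on balls of radius comparable to $|\hat x|+\sigma^{-3/2}\Lambda^{-1}$ control the higher derivatives. Thus
\[
\varphi^{\rm out}=\OO(\sigma^k\Lambda^{1/2}),\qquad \nabla\varphi^{\rm out}=\OO(\sigma^k\Lambda^{-1/2}),
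\]
and with $\delta\varphi=\varphi^{\rm in}+\varphi^{\rm out}$ the increment has order $k$.

\textbf{Step 3: the new errors.} The definitions give, for any increment of order $k$,
\begin{equation}\label{incr}
\delta\bar u=\OO\big(\sigma^k(\w^2+m\w^{1/2})\big),\qquad
\delta\bar h=-\Lambda^{-1}\tilde\pt_\tau\delta\varphi+\OO\big(\sigma^k(\w+\sigma\w^{1/2})\big).
\end{equation}
The terms with $\w^{1/2}$ occur only for $|x|\lesssim\Lambda$, and the first term of $\delta\bar h$ is $\OO(\sigma^k\Lambda^{-1/2})$. In particular, comparison with the zero tuple gives $\bar h=\OO(\w^2+\sigma\w+\sigma^2\Lambda^{-1/2})$.

Consider first $|x-x_i|\le\sigma^{-1/6}$. Each term in the increment of the errors that is absent from \eqref{lin} is of one of three kinds. It may contain, besides an increment, a factor $\OO(\sigma)$: an entry of the old or new tuple, a velocity $\dot x_j$, or the field of another vortex. It may contain a parameter derivative from \eqref{dt}, and is then $\OO(\sigma^{k+1})$ because $\Lambda^{-1/2}\le\sigma$. Or it may come from $\nabla\varphi^{\rm out}$ or from the increments at the other vortices, whose fields are $\OO(\sigma^{k+1/2})$ here. So the new errors are $\OO(\sigma^{k+1/2})$ in this region. This suffices, since $\w^{3/2}\gtrsim\sigma^{1/4}$.

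In the remaining region $\w^{3/2}\lesssim\sigma^{1/4}$, and only $E^2$ is involved. There $\bar\varrho-1=\OO(\sigma^{1/4})$, $\delta\bar\varrho=\OO(\sigma^k)$ and $m^{-1}\Delta\delta\phi_c=\OO(\sigma^{k+2}\Lambda^{-2})$. The increment of $\bar D$ multiplies bounds by $\sigma^k(\sigma+\w)$. With \eqref{mD}, \eqref{incr}, the bound on $\bar h$ and $\mathsf R'(0)=\frac35$, this gives
\[
\delta E^2=\big(\Delta-\tfrac35\Lambda^{-2}\tilde\pt_\tau^2\big)\delta\varphi+\OO(\sigma^{k+1/4}\w^{3/2}).
\]
The first term equals $\chi_R\sum\Delta\varphi_i$ for $|x|\ge2\sigma^{-3/2}$. For smaller $|x|$ the difference is $\OO(\sigma^k\Lambda^{-3/2})$, hence $\OO(\sigma^{k+3/4}\w^{3/2})$. Finally $\chi_R\sum\Delta\varphi_i=-E^2+\OO(\sigma^k\w^3)$ by Lemma \ref{inner}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{app}]
Apply Lemma \ref{step} until the errors have order $k=M+1$. The density $\varrho^*=\Phi_i^*\bar\varrho$ then satisfies
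\[
\pt_t\varrho^*+\dv\big(\varrho^*(U_i+e_i)\big)=\OO(\sigma^k),\qquad \la\varrho^*\ra_\vt=\varrho_i+\OO(\sigma^k).
\]
Averaging gives $\dv(\varrho_ie_i^ry)=\OO(\sigma^k)$, so the counterterm $e_i^ry$ is $\OO(\sigma^k)$. Consequently
\[
(\Omega_i+e_i^\vt)\pt_\vt(\varrho^*-\varrho_i)=-\pt_t(\varrho^*-\varrho_i)+\OO(\sigma^k).
\]
At fixed $y$ the derivative $\pt_t$ gains $\sigma^2$, so repeated use of this identity gives $\varrho^*-\varrho_i=\OO(\sigma^k)$. This proves (c). By \eqref{mom}, and because $\w^{3/2}$ is bounded in $L^2$, it also bounds the error in \eqref{isen}.

Now restrict everything to the integral curve of \eqref{dt} through $(0,z(0))$. Along it $d\mathsf z/d\tau=O(\sigma)$. Properties (a) and (b) follow from Step 1 and \eqref{incr}, since $m\sigma^2\w^{1/2}\lesssim\sigma\w$ for $|x|\lesssim\Lambda$. Every correction after the first carries an extra factor $\sigma^{1/4}$. Hence any finite list of the constants is independent of $M$ for $\sigma\le\sigma_0(M)$.
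\end{proof}

\subsection{Remainder estimates}
We now assume the hypotheses of Theorem \ref{stab}. All time norms are taken over $I$, and
\[
\|f\|_{LE}=\|\w^{3/4}f\|_{L^2_{t,x}},\qquad \|f\|_{LE^*}=\|\w^{-3/4}f\|_{L^2_{t,x}}.
\]
Calder\'on--Zygmund operators, and in particular $\mathbb Q$, are bounded in both norms (see the Appendix). A quantity is called \emph{negligible} if it is at most $\sigma^{-C}\mathcal B$, with $C$ independent of $M$. We take $\tau_0$ so small that $\int_I|\dot x_i|^2\le1$.

By Lemma \ref{transport}, $s$ and $u_3$ are negligible in $L^\infty H^3$. Therefore
\begin{equation}\label{rem}
\begin{aligned}
\bar Dp_R+u_R\cdot\nabla\bar p+\tfrac23p_R\dv\bar u+m^{-1}\bar c_1\dv u_R&=f_p,\\
\bar Du_R+u_R\cdot\nabla\bar u+m^{-1}\nabla p_R&=f_u,
\end{aligned}
\end{equation}
with $f_p,f_u$ negligible in $L^2H^2$. They include the quadratic terms and, by \eqref{hyp}, the viscous terms.

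\begin{proposition}\label{L2}
The norm $\|Y_R\|_{L^2_{t,x}}$ is negligible.
\end{proposition}

\begin{proof}
\textbf{Step 1: decomposition.} Let $u^0$ solve $\bar Du^0+(\nabla\bar u)^Tu^0=f_u$ with $u^0(t_0)=u_R(t_0)$. This is the transport equation for a one-form, so the flow bounds of Lemma \ref{transport} make $u^0$ negligible in $L^\infty H^2$. Taking curls, we find $\curl(u_R-u^0)=\sum\omega_i$, where
\begin{equation}\label{omi}
\pt_t\omega_i+\dv(\omega_i\bar u+\bar\omega_iu_R)=0,\qquad\omega_i(t_0)=0 .
\end{equation}
Each $\omega_i$ has mean zero and, by (c), is supported in $\Phi_i(B_{3/2})$. Define
\[
\zeta_i=\frac1{\alpha_i}\int x\,\omega_i,\qquad \omega_i^\flat=\omega_i+\zeta_i\cdot\nabla\bar\omega_i,\qquad \mathsf u_i=K_B\star\omega_i^\flat,\qquad \bar u_i=K_B\star\bar\omega_i .
\]
Then $\omega_i^\flat$ has zero mean and zero first moments, and
\begin{equation}\label{dec}
u_R=a+\mathbb Pu^0+\sum_i(\mathsf u_i-\zeta_i\cdot\nabla\bar u_i),\qquad p_R=n-m\sum_i\zeta_i\cdot\nabla h_i .
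\end{equation}
Here $a=\mathbb Qu_R$, and the second identity defines $n$. Put
\[
\mathcal S=\sum_i\big(\|\mathsf u_i\|_{L^2_{t,x}}+\|\dot\zeta_i\|_{L^2_t}\big).
\]
We call a quantity \emph{small} if it is at most $(Cm+C_*\tau_0+C_*\sigma)\mathcal S$ plus a negligible term. For instance, $\sigma^2\|\zeta\|_{L^2_t}\le\tau_0\|\dot\zeta\|_{L^2_t}$ is small. We shall prove that $\mathcal S$ is small. If $m_0$, and then $\tau_0$ and $\sigma$, are small enough, it follows that $\mathcal S$ is negligible.

\textbf{Step 2: the sound.} For a divergence-free field $V$ we have $\mathbb Q(\bar u\cdot\nabla V)=\mathbb Q(V\cdot\nabla\bar u-V\dv\bar u)$. With $V=\mathbb Pu_R$, system \eqref{rem} gives
\begin{align*}
\bar Dn+\frac{\bar c_1}m\dv a&=f_p-u_R\cdot\nabla\bar p-\tfrac23p_R\dv\bar u+m\sum\bar D(\zeta_i\cdot\nabla h_i),\\
\bar Da+\frac1m\nabla n&=\mathbb Qf_u-(\nabla\bar u)^Ta-\mathbb Q\big(\bar\omega a^\perp+2V\cdot\nabla\bar u-V\dv\bar u\big)+\sum\nabla(\zeta_i\cdot\nabla h_i).
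\end{align*}
Insert \eqref{dec}. For an isolated vortex the terms proportional to $\zeta_i$ cancel, because
\[
\pt_k(U_i\cdot\nabla h_i)=0,\qquad \nabla\pt_kh_i=-2\,\mathbb Q(\pt_kU_i\cdot\nabla U_i).
\]
Before $\mathbb Q$ is applied, what is left of them is bounded by $C_*\sigma^2\w^2|\zeta|$. This follows from (a) and (b), using $\bar u_i-U_i=\OO(\sigma^2\w^2)$, $|\bar u-\dot x_i-U_i|\le C_*\sigma^2\la x-x_i\ra^2$, and $\la x-x_i\ra^{-2}\la x-x_j\ra^{-2}\le C_*\sigma^2\w^2$ for $i\ne j$.

All other terms, apart from $f_p$ and $\mathbb Qf_u$, have coefficients bounded by $C\w^2$. Their $LE^*$ norm is at most $C(\|(n,a)\|_{LE}+\mathcal S)$ plus a negligible term. Replacing $n$ by $\bar c_1^{-1/2}n$ makes the system symmetric and adds only terms of the same kinds. Lemma \ref{sound} now shows that
\begin{equation}\label{ac}
\|(n,a)\|_{LE}\ \text{is small},\qquad \|(n,a)\|_{L^\infty L^2}\le C_*\mathcal S+\text{negligible}.
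\end{equation}

\textbf{Step 3: the translations.} By \eqref{omi} and the oddness of $K_B$,
\[
\alpha_i\dot\zeta_i=\int(\bar u-\bar u_i)\,\omega_i+\int\bar\omega_i\Big(a+\mathbb Pu^0+\sum_{j\ne i}K_B\star\omega_j\Big).
\]
Since $\omega_j$ has mean zero, $|\int\psi\,\omega_j|\le C\|\nabla\psi\|_{L^\infty(B(x_j,3))}(\|\mathsf u_j\|_{L^2}+|\zeta_j|)$ for every $\psi$. Hence the first integral, and the fields $K_B\star\omega_j$ on $B(x_i,4)$, are bounded by $C_*\sigma^2\sum_j(\|\mathsf u_j\|_{L^2}+|\zeta_j|)$. By \eqref{ac}, $\|\dot\zeta_i\|_{L^2_t}$ is small.

\textbf{Step 4: straightening a core.} Fix $i$ and set
\[
\varrho^\flat=m\mathsf R'(m\bar p)(p_R+\zeta_i\cdot\nabla\bar p),\qquad u^\flat=u_R+\zeta_i\cdot\nabla\bar u-\dot\zeta_i .
\]
By Steps 2 and 3, $\varrho^\flat$ and $u^\flat-\mathsf u_i$ are small in $L^2_tL^2(B(x_i,4))$. Apply $\zeta_i\cdot\nabla$ to the equations for $\bar\varrho$ and $\bar\omega_i$, and add the results to \eqref{rem} and \eqref{omi}. Up to terms negligible in $L^2_{t,x}$, we get
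\[
\pt_t\varrho^\flat+\dv(\varrho^\flat\bar u+\bar\varrho u^\flat)=0,\qquad \pt_t\omega_i^\flat+\dv(\omega_i^\flat\bar u+\bar\omega_iu^\flat)=0 .
\]
Let $\Phi$ be $\Phi_i$ composed on the right with the rotation by the angle $\int_{t_0}^te_i^\vt(t',r)dt'$. Modify it outside $B_2$ so that $\Phi=x_i+y$ outside $B_3$. Then $\|\Phi-x_i-y\|_{C^4}\le C_*(\tau_0+\sigma)$, and on $B_2$ property (c) holds for $\Phi$ without the term $e_i^\vt$. Put
\[
\varrho^*=\Phi^*\varrho^\flat,\qquad \omega^*=\Phi^*\omega_i^\flat,\qquad J=\varrho_i(\nabla\Phi)^{-1}u^\flat\circ\Phi,\qquad \varpi_i=W_i/\varrho_i,\qquad D_0=\pt_t+\Omega_i\pt_\vt .
\]
On $B_2$, again up to negligible terms,
\begin{equation}\label{pull}
D_0\varrho^*+\dv J=0,\qquad D_0(\omega^*-\varpi_i\varrho^*)+\frac{\varpi_i'}r\,y\cdot J=0 .
\end{equation}
Write $K_B\star\omega^*=\nabla^\perp\psi$. This is the Leray projection of $(\nabla\Phi)^T\mathsf u_i\circ\Phi$, while $(\det\nabla\Phi)(\nabla\Phi)^{-1}\mathsf u_i\circ\Phi$ is divergence free. Hence $\nabla^\perp\psi-\mathsf u_i\circ\Phi$ is small in $L^2(I\times\R^2)$, and $J'=J-\nabla^\perp\psi$ is small in $L^2(I\times B_2)$.

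\textbf{Step 5: inviscid damping.} Let $\Delta\Upsilon=\varrho^*$ in $B_2$ with zero boundary values, and $\Xi=y\cdot\nabla\Upsilon$. Then $\Xi$ is small in $L^2H^1$. By the first equation of \eqref{pull}, $\nabla\pt_t\Upsilon$ is small in $L^2$ and, up to a negligible gradient,
\[
J'+\varrho^*U_i+\nabla\pt_t\Upsilon=\nabla^\perp\Psi,
\]
with $\nabla\Psi$ small in $L^2$. The scalar product with $y$ gives $y\cdot J=-\pt_\vt(\psi+\Psi-\Omega_i\Xi)-D_0\Xi$. Define
\[
\tilde\omega=\omega^*-\dv(\varpi_i\nabla\Upsilon)=\omega^*-\varpi_i\varrho^*-\frac{\varpi_i'}r\Xi,\qquad \Delta\tilde\psi=\tilde\omega .
\]
Then $\tilde\omega$ has mean zero and negligible initial value, and $\nabla(\tilde\psi-\psi)$ is small. Up to a negligible source,
\[
D_0\tilde\omega-\frac{W_i'}r\pt_\vt\tilde\psi=\pt_\vt f,\qquad f=\frac{\varpi_i'}r(\psi+\Psi-\Omega_i\Xi)-\frac{W_i'}r\tilde\psi .
\]
We may discard the radial part of $f$. Since $\|\varpi_i-W_i\|_{C^3}\le Cm^2$, Poincar\'e's inequality then shows that $\nabla f$ is small in $L^2$. The first moments of $\omega_i^\flat$ vanish, so
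\[
\int y\,\tilde\omega=\int(\Phi^{-1}(x)-x+x_i)\,\omega_i^\flat+\int\varpi_i\nabla\Upsilon
\]
is small in $L^2_t$. By Lemma \ref{damping}, $\nabla\tilde\psi$ is small, and therefore so is $\mathsf u_i$.

Thus $\mathcal S$ is small, hence negligible. The proposition follows from \eqref{dec} and \eqref{ac}.
\end{proof}

\subsection{Higher derivative estimates}
\begin{proof}[Proof of Theorem \ref{stab}]
Call a quantity \emph{admissible} if it is at most $\sigma^{-C}(\mathcal B+\|Y_R\|_{L^2H^2})$. The usual energy estimate for the symmetrizable system \eqref{rem} shows that $\|Y_R\|_{L^\infty H^2}$ is admissible.

Let $\varpi=\curl u/\mathsf R(mp)$ and $\bar\varpi=\bar\omega/\bar\varrho$. By \eqref{NS},
\[
(D-\nu_2\Delta)(\varpi-\bar\varpi)=-u_R\cdot\nabla\bar\varpi+\dots
\]
The omitted terms contain $\nabla s$, or $r$, or the error of $\bar Y$, or $\kappa\Delta\bar\varpi$, or a factor $\kappa$ and derivatives of $Y$ of order at most two. They are negligible in $L^2H^2$. By Lemma \ref{transport}, $\varpi-\bar\varpi$ is admissible in $L^\infty H^2$, and hence so is $\curl u_R$.

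Next, for $|\beta|=2$ let $n=\pt^\beta\dv u_R$ and $a=\pt^\beta\nabla p_R$. Differentiating the nonlinear equations for $Y_R$ gives
\[
Dn+\frac{c_2}m\dv a=\nu_1\Delta n+f,\qquad Da+\frac{c_1}m\nabla n=\nu_1\Delta a+f' .
\]
The sources consist of terms bounded by $C\w^2|\nabla^3Y_R|$ and terms admissible in $L^2_{t,x}$. This remains true when $n$ is multiplied by $(c_1/c_2)^{1/2}$, which makes the system symmetric. Indeed, $m^{-1}\nabla c_k=O(|\nabla Y|)$, and $Dc_k=O(|\dv u|)$ up to terms negligible in $L^2L^\infty$.

We apply Lemma \ref{sound}, taking for $B_1$ the coefficients at $\bar Y$, so that $\|B_2\|_{W^{1,\infty}}\le CX$. Combined with the weighted div--curl estimate, it gives
\[
\|\nabla^3Y_R\|_{LE}\le Cm\|\nabla^3Y_R\|_{LE}+\text{admissible}.
\]
So this norm is admissible. By the same lemma $\|(n,a)\|_{L^\infty L^2}$ is admissible, and therefore $X$ is. Finally,
\[
\|Y_R\|_{L^2H^2}\le C\|Y_R\|_{L^2_{t,x}}^{1/3}\big(|I|^{1/2}X\big)^{2/3},
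\]
and Proposition \ref{L2} with Young's inequality gives $X\le\sigma^{-A}\mathcal B$.
\end{proof}

\section{Construction of the Boltzmann solutions}\label{kin}
Write $F=\mu+m\sqrt\mu f$, and let
\[
Lf=-2\mu^{-1/2}Q(\mu,\sqrt\mu f),\qquad \Gamma(f,g)=\mu^{-1/2}Q(\sqrt\mu f,\sqrt\mu g).
\]
Let $P$ be the orthogonal projection of $L^2_v$ onto the five-dimensional space $\mathcal N=\ker L$. We write $|\cdot|$ for the norm of $L^2_v$, and $|g|_*=|\la v\ra^{1/2}g|$. The corresponding $H^j_x$ norms are $\|\cdot\|_j$ and $\|\cdot\|_{j,*}$. We use the following standard facts \cite{Guo04,Guo06,Kaw}. Both $L$ and $\Gamma$ take values in $\mathcal N^\perp$, and
\begin{equation}\label{coll}
\la Lg,g\ra\simeq|g|_*^2\ \text{ on }\mathcal N^\perp,\qquad |\la v\ra^{-1/2}\Gamma(f,g)|\le C(|f||g|_*+|f|_*|g|).
\end{equation}
Moreover, there is a quadratic functional with $|\mathcal I(f)|\le C\|f\|_0\|\nabla f\|_0$ such that, whenever $m\pt_tf+v\cdot\nabla f=\mathsf r\in\mathcal N^\perp$,
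\begin{equation}\label{kaw}
m\frac d{dt}\mathcal I(f)+\|\nabla Pf\|_0^2\le C\big(\|\nabla(I-P)f\|_0^2+\|\la v\ra^{-1/2}\mathsf r\|_0^2\big).
\end{equation}

\subsection{Macro--micro decomposition}
Let $V=Pf$. The Maxwellian with the same moments as $F$ is $\mu+m\sqrt\mu f_V$, where $f_V=V+m^{-1}\mathsf e(mV)$. The map $\mathsf e$ takes values in $\mathcal N^\perp$, is smooth near $0$ in every polynomially weighted $L^2_v$ space, and vanishes to second order at $0$. We denote by $Y^F$ the variables $(p,u,s,u_3)$ of this Maxwellian. Then $mY^F$ and $mV$ are related by a fixed local diffeomorphism that preserves the origin.

Put $g=f-f_V\in\mathcal N^\perp$ and
\[
L_V=L-2m\Gamma(f_V,\cdot),\qquad \mathcal C=Lf-m\Gamma(f,f)=L_Vg-m\Gamma(g,g).
\]
Equation \eqref{BEm} is $m\pt_tf+v\cdot\nabla f=-\mathcal C/(m\kappa)$. It splits into
\begin{align}
m\pt_tV+\mathsf A^k\pt_kV+P(v\cdot\nabla g)&=0,\label{macro}\\
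m\pt_tg+\Pi(v\cdot\nabla g)+\mathsf C^k\pt_kV&=-\frac1{m\kappa}\mathcal C,\label{micro}
\end{align}
where, with $\mathsf e'=\mathsf e'(mV)$,
\[
\mathsf A^k=Pv_k(I+\mathsf e'),\qquad \Pi=I-(I+\mathsf e')P,\qquad \mathsf C^k=\Pi v_k(I+\mathsf e').
\]
The $\mathsf A^k$ are the matrices of the Euler system. They are symmetrized by the Hessian $S(mV)=I+O(m|V|)$ of its entropy.

\subsection{$L^2$ estimates}
In this and the next subsection we consider a solution on $[0,t_*]$, $t_*\le T\sigma^{-2}$, such that
\begin{equation}\label{B}
\|V\|_{L^\infty}+\|\nabla V\|_2\le C,\quad \|g\|_3\le1\ \text{ on }[0,t_*],\qquad \|\nabla f(0)\|_9\le C,\quad \|g(0)\|_3\le C\sigma^q .
\end{equation}
Let $\delta=\sigma^{q/2}$, so that $\sqrt\kappa\le\delta$. The energy and the dissipation are
\begin{align*}
\mathcal E_j&=\|\nabla V\|_{j-1}^2+\|g\|_j^2+m^2\kappa^2\|\nabla f\|_j^2,\\
\mathcal D_j&=\kappa\|\nabla V\|_j^2+\frac1{m^2\kappa}\|g\|_{j,*}^2+\kappa\|\nabla g\|_{j,*}^2 .
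\end{align*}

\begin{proposition}\label{kinest}
For $3\le j\le9$,
\begin{equation}\label{scale}
\sup\mathcal E_j+\int_0^{t_*}\mathcal D_j\le C_*\sigma^{-2}\kappa^{3-j},\qquad
\sup\|g\|_3^2+\frac1{m^2\kappa}\int_0^{t_*}\|g\|_{2,*}^2\le C_*\sigma^{-2}\delta^2 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{coll}, \eqref{B} and the Moser inequalities,
\begin{equation}\label{tame}
\|\la v\ra^{-1/2}(\mathcal C-Lg)\|_j\le Cm\big(\|g\|_{j,*}+(\|\nabla V\|_{j-1}+\|g\|_j)\|g\|_{2,*}\big).
\end{equation}
For $j=2,3$ the right side is at most $Cm\|g\|_{j,*}$. The $H^j$ estimate for \eqref{micro} then gives
\begin{equation}\label{gonly}
\frac d{dt}\|g\|_j^2+\frac c{m^2\kappa}\|g\|_{j,*}^2\le C\kappa\big(\|\nabla V\|_j^2+\|g\|_{j+1}^2\big).
\end{equation}
For $j=2$ the right side is at most $C\kappa$. Hence $\ell=\|g\|_{2,*}^2/(m^2\kappa)$ satisfies $\int\ell\le C_*\sigma^{-2}\delta^2\le1$.

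Now let $j\ge3$ and $\mathcal R_j=\|\nabla V\|_{j-1}^2+m\mathcal D_j+\ell\mathcal E_j$. Test the derivatives of \eqref{macro} with $S\pt^\gamma V$ for $1\le|\gamma|\le j$, and those of \eqref{micro} with $\pt^\gamma g$ for $|\gamma|\le j$. The constant-coefficient cross terms of size $1/m$ cancel when $\gamma\ne0$. When $\gamma=0$ they are absorbed at the cost of $C\kappa\|\nabla V\|_0^2$. The other cross terms are bounded by $C(\|\nabla V\|_j+\|g\|_{j+1})\|g\|_j\le Cm\mathcal D_j$. Also $\pt_tS$ is bounded, by \eqref{macro}. Thus
\[
\frac d{dt}\Big(\sum_{1\le|\gamma|\le j}\la S\pt^\gamma V,\pt^\gamma V\ra+\|g\|_j^2\Big)+\frac c{m^2\kappa}\|g\|_{j,*}^2\le C\mathcal R_j .
\]
Next we use the equation for $f$ itself. Since $\|\nabla((I-P)f-g)\|_{j,*}\le Cm\|\nabla V\|_j$, estimates \eqref{tame} and \eqref{kaw} give
\begin{align*}
m^2\kappa^2\frac d{dt}\|\nabla f\|_j^2+c\kappa\|\nabla g\|_{j,*}^2&\le C\mathcal R_j,\\
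m\kappa\frac d{dt}\sum_{1\le|\gamma|\le j}\mathcal I(\pt^\gamma f)+c\kappa\|\nabla V\|_j^2&\le C\Big(\kappa\|\nabla g\|_j^2+\frac{\|g\|_{j,*}^2}{m^2\kappa}+\mathcal R_j\Big).
\end{align*}
Add the first two of these three inequalities and a small multiple of the third. For small $m$ we obtain a functional $\tilde{\mathcal E}_j\simeq\mathcal E_j$ with
\[
\frac d{dt}\tilde{\mathcal E}_j+c\mathcal D_j\le C\|\nabla V\|_{j-1}^2+C\ell\tilde{\mathcal E}_j .
\]
The first term on the right is bounded when $j=3$, and is at most $C\kappa^{-1}\mathcal D_{j-1}$ when $j>3$. Gronwall's lemma and induction give the first part of \eqref{scale}. Finally, \eqref{gonly} with $j=3$ gives $\|g\|_3^2\le\|g(0)\|_3^2+C\kappa^2\sup\mathcal E_4$.
\end{proof}

\subsection{Reduction to the fluid system}
By \eqref{scale}, each derivative beyond the third costs $\kappa^{-1/2}$. Consequently the principal viscous terms are the only kinetic corrections that are not small in $H^3$.

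\begin{proposition}\label{reduce}
Under \eqref{B} there is a solution $Y$ of \eqref{NS}, with $Y-Y^F\in C([0,t_*];H^5)$, such that
\[
\|Y-Y^F\|_{L^\infty H^3}+\|r\|_{L^2H^3}+\kappa\|\nabla Y\|_{L^\infty H^3}\le\sigma^{-C}\delta .
\]
\end{proposition}

\begin{proof}
By \eqref{coll}, $L_V$ is invertible from $\la v\ra^{-1/2}L^2_v\cap\mathcal N^\perp$ to its dual, and the inverse is smooth in $mV$. Let $\mathsf T_k=Pv_kL_V^{-1}$ and $\hat V=V-m\kappa\pt_k(\mathsf T_kg)$. Solve \eqref{micro} for $L_Vg$ and substitute in \eqref{macro}. This gives
\[
\pt_t\hat V+\frac1m\mathsf A^k\pt_kV-\kappa\pt_k(\mathsf T_k\mathsf C^l\pt_lV)
=\pt_k\Big(\kappa\mathsf T_k\Pi(v\cdot\nabla g)-m\kappa(\pt_t\mathsf T_k)g-\mathsf T_k\Gamma(g,g)\Big).
\]
By \eqref{scale}, the right side is bounded in $L^2H^{3+j}$ by $\sigma^{-C}\delta\kappa^{-j/2}$ for $j=0,1$. For the last term we use
\[
\|\mathsf T_k\Gamma(g,g)\|_{4+j}\le C\|g\|_2\|g\|_{4+j,*}+C\|g\|_{2,*}\big(\|g\|_{4+j}+\|\nabla V\|_{3+j}\big).
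\]
Replacing $V$ by $\hat V$ on the left produces errors of the same size. The left side is then the first Chapman--Enskog approximation. That is, it is the compressible Navier--Stokes--Fourier operator, whose viscosity and conductivity are smooth positive functions of the temperature \cite{BGL,LYY}.

Let $Y$ be, for the moment, the variables of $\hat V$. Below, $\approx$ omits the errors just found and the terms $\kappa\nabla Y\nabla Y$. It also omits $\kappa$ times one derivative of any of these or of $\kappa\nabla^2Y$, all with smooth coefficients. By \eqref{scale}, every omitted term is bounded by $\sigma^{-C}\delta$ in $L^2H^3$. The system reads
\begin{align*}
Dp+\frac{c_1}m\dv u&\approx\kappa(\lambda_1\Delta p+\lambda_2\Delta s),& Ds&\approx\kappa(\lambda_3\Delta s+\lambda_4\Delta p),\\
Du+\frac{c_2}m\nabla p&\approx\kappa\eta\big(\Delta u+\tfrac13\nabla\dv u\big),& Du_3&\approx\kappa\eta\Delta u_3,
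\end{align*}
with coefficients smooth in $mY$ and $\lambda_1,\lambda_3,\eta>0$. To remove the cross diffusion, replace $u$ and $s$ by
\[
u+\frac{m\kappa}{c_1}\Big(\big(\tfrac23\eta-\tfrac12\lambda_1\big)\nabla p-\lambda_2\nabla s\Big),\qquad s+\frac{m\kappa\lambda_4}{c_2}\dv u .
\]
We have $m\kappa D\nabla p\approx-\kappa c_1\nabla\dv u$, $m\kappa D\dv u\approx-\kappa c_2\Delta p$ and $m\kappa D\nabla s\approx0$. So the new variables solve \eqref{NS} with
\[
\nu_1=\kappa\big(\tfrac12\lambda_1+\tfrac23\eta\big),\qquad\nu_2=\kappa\eta,\qquad\nu_3=\kappa\lambda_3 .
\]
Both changes of variables are bounded in $H^3$ by $C\kappa\sqrt{\mathcal E_4}\le\sigma^{-C}\delta$. The bound on $\kappa\nabla Y$ follows from \eqref{scale} as well.
\end{proof}

\subsection{Nonlinear iterations for the remainder}\label{iter}
With $\tau_0$ and $A$ from Theorem \ref{stab}, set
\[
k_0=\lceil T/\tau_0\rceil,\qquad M=k_0(A+1)+2A+6 .
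\]
Then choose $q$ so large that the bound in Proposition \ref{reduce}, and the bound for $\|g\|_3$ in \eqref{scale}, are at most $\sigma^{2M+1}$. Let $\mathcal M^{\rm in}=\mu+m\sqrt\mu f^{\rm in}$ be the Maxwellian with variables $\bar Y(0)$. After rescaling, \eqref{data} implies $\|f(0)-f^{\rm in}\|_{10}\le\sigma^q$.

For fixed $m$ and $\kappa$ we use the standard local theory near $\mu$ \cite{Guo04}. It is applied to $f-f^{\rm in}$, whose equation has the source $v\cdot\nabla f^{\rm in}\in H^\infty_xL^2_v$. It gives a solution $F\ge0$ with $f-f^{\rm in}$ continuous in $H^{10}_xL^2_v$. The solution continues as long as this norm stays finite and $m(\|f\|_{L^\infty_xL^2_v}+\|\nabla f\|_2)$ stays small.

\begin{proposition}\label{close}
The solution exists on $[0,T\sigma^{-2}]$, and $\|Y^F-\bar Y\|_{H^3}+\|g\|_3\le\sigma^{2A+5}$ on this interval.
\end{proposition}

\begin{proof}
Consider an interval $[0,t_*]$ on which $\|Y^F-\bar Y\|_{H^3}+\|g\|_3\le\sigma^{2A+4}$. Then \eqref{B} holds, and Proposition \ref{reduce} gives a solution $Y$ of \eqref{NS} that satisfies \eqref{hyp} with $X\le2\sigma^{2A+4}$. The term $\sigma^{-A}X^{3/2}$ in Theorem \ref{stab} can therefore be absorbed.

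Divide $[0,t_*]$ into at most $k_0$ intervals of length at most $\tau_0\sigma^{-2}$, and let $X_k$ be the value of $X$ on the $k$th one. Then
\[
X_k\le2\sigma^{-A}(X_{k-1}+\sigma^M),\qquad X_0:=\|Y_R(0)\|_{H^3}\le\sigma^M .
\]
Hence $X_k\le\sigma^{M-k(A+1)}\le\sigma^{2A+6}$. This improves the assumed bound to $\sigma^{2A+5}$. By \eqref{scale} and \eqref{macro}, $\|f-f^{\rm in}\|_{10}$ stays finite. A continuity argument finishes the proof.
\end{proof}

\subsection{Proof of the main theorems}
Put $z_i^\sigma(t)=\sigma x_i(t/\sigma^2)$. By Propositions \ref{close} and \ref{app}(a), $Y^F$ is within $C_*\sigma^2$ of $\sum_i(mh_i,U_i,0,0)$ in $L^\infty$. The latter are the variables of $\mathcal M_{z^\sigma}$. So the left side of \eqref{concl} is at most $C_*m\sigma^2=C_*\eps\sigma$, which proves Theorem \ref{main}.

For Corollary \ref{cor}, recall that $U=K_B$ outside $B_1$. Linearizing $\mathcal M_{z^\sigma}$ at $\mu$ costs $C\eps^2d(t,x)^{-2}$, and replacing $z^\sigma$ by $z$ costs $C_*\eps\sigma d(t,x)^{-2}$.

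For Theorem \ref{vort}, Proposition \ref{app}(c) gives $\|\bar\omega-\sum W_i\|_{L^1}\le C_*\sigma^2$, and this norm is invariant under the rescaling. By Proposition \ref{close}, the rest of the vorticity is bounded by $C\sigma^2$ in the original variables.

For Theorem \ref{euler}, note that the rescaled system \eqref{CE} is \eqref{NS} with $\kappa=0$, $r=0$ and $u_3=0$. Its local $H^{10}$ solution continues as long as $Y$ stays bounded in $W^{1,\infty}$ and $mY$ stays small. The iteration in the proof of Proposition \ref{close} applies to it directly, and the estimates follow as above. \qed

\section{Appendix}
We prove here the three linear estimates used in Section \ref{fluid}.

\begin{lemma}\label{transport}
On $I$, the differential of the flow of $\bar u$ between any two times is bounded in $C^4$ by $\sigma^{-C}$. If $j\in\{2,3\}$, $\nu\ge0$ and $(\bar D+u_R\cdot\nabla)f=\nu\Delta f+f_1$, then
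\begin{align*}
\sup_I\|f\|_{H^j}^2\le\sigma^{-C}\Big(&\|f(t_0)\|_{H^j}^2+\|f_1\|_{L^2H^j}^2+\int_I\|u_R\|_{H^3}\|f\|_{H^j}^2\\
&+\int_I(\|\nu\|_{L^\infty}+\|\nabla\nu\|_{H^2})\|f\|_{H^{j+1}}\|f\|_{H^j}\Big).
\end{align*}
\end{lemma}

\begin{proof}
Let $\eta$ be a tangent vector carried along a trajectory. While $|y|=|x-x_i|\le2d/\sigma$, put $\beta_i=\mathsf V_i\wedge\eta$ and $\gamma_i=\sigma^2\la y\ra|\eta|$. Then
\[
\dot\beta_i=\beta_i\dv\mathsf V_i+\pt_t\mathsf V_i\wedge\eta,\qquad
|\eta\cdot(\eta\cdot\nabla U_i)|\le\frac{|\Omega'|}\Omega|U_i\wedge\eta||\eta|\le\frac{C_*}{\la y\ra}(|\beta_i|+\gamma_i)|\eta| .
\]
By (b) and $y\cdot U_i=0$, it follows that $|\dot\beta_i|+|\dot\gamma_i|\le C_*\sigma^2(|\beta_i|+\gamma_i)$. Consider
\[
\mathcal G=\sum_i\chi_i\beta_i^2+\sigma^4|\eta|^2\min\big\{\min_i\la x-x_i\ra,\ d/\sigma\big\}^2 .
\]
Where the minimum equals $d/\sigma$, we have $|\nabla\bar u|+|\bar D\chi_i|\le C_*\sigma^2$ and $|\beta_i|\le C_*\sigma|\eta|$. Hence $|\dot{\mathcal G}|\le C_*\sigma^2\mathcal G$ everywhere. Since $\sigma^4|\eta|^2\le\mathcal G\le C|\eta|^2$, the differential of the flow is bounded by $C_*\sigma^{-2}$. Each higher derivative solves the same linear equation, with a source that is polynomial in the lower ones. Duhamel's formula bounds it by a power of $\sigma$.

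Now compose $f$ with the flow. This removes $\bar u\cdot\nabla$ and turns $\Delta$ into an elliptic operator with coefficients bounded by $\sigma^{-C}$. The standard $H^j$ estimate gives the second claim.
\end{proof}

For $L\ge1$, let $\w_L=(L+\min_i|x-x_i|)^{-1}$. The weight $\w_L^{3/2}$ is comparable to $\sum_i(L+|x-x_i|)^{-3/2}$, so it is an $A_1$ weight with constant depending only on $N$. The maximal operator and Calder\'on--Zygmund operators are therefore bounded on $L^2(\w_L^{\pm3/2}dx)$, uniformly in $L$ and in the centers \cite[Chapter V]{Stein}.

\begin{lemma}\label{sound}
Let $w=(n,a)\in C(I;H^1)$, with $\curl a=0$, solve
\[
(\pt_t+b\cdot\nabla)w+\Big(\frac{c_0}m+b_0\Big)(\dv a,\nabla n)=\nu\Delta w+f_1+f_2,\qquad c_0=\sqrt{5/3},\quad \nu\ge0 .
\]
Suppose that $\int_I|\dot x_i|^2\le1$, and that $(b_0,b)=B_1+B_2$ with $|B_1|\le C\w$ and $|\nabla B_1|\le C\w^2$. Then, for $m\le m_0$,
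\[
\|w\|_{L^\infty L^2}^2+m^{-1}\|w\|_{LE}^2\le C\big(m\|f_1\|_{LE^*}^2+\mathcal R^2\big),
\]
where
\[
\mathcal R^2=\|w(t_0)\|_{L^2}^2+\|f_2\|_{L^1L^2}^2+\int_I\big(\|B_2\|_{W^{1,\infty}}\|w\|_{L^2}^2+\|\nu\|_{W^{1,\infty}}\|w\|_{H^1}\|w\|_{L^2}\big).
\]
\end{lemma}

\begin{proof}
\textbf{Frequency decomposition.} Let $P_1$ be the Fourier multiplier $1-\chi(2\xi)$, and let $P_\lambda$ be $\chi(\xi/\lambda)-\chi(2\xi/\lambda)$ for $\lambda=\frac12,\frac14,\dots$. Then $w_\lambda=P_\lambda w$ solves the same system, with commutators added to the sources. The hypotheses imply
\[
|B_1(x)-B_1(x')|\le C|x-x'|\,\w(x)\w(x').
\]
Integrating by parts in the kernel of the commutator, we get $\|[B_1,P_\lambda]\nabla w\|_{LE^*}\le C\|w\|_{LE}$. In the same way, the commutators with $B_2$ and $\nu$ are bounded in $L^2_x$ by $C\|\nabla B_2\|_{L^\infty}\|w\|_{L^2}$ and $C\|\nabla\nu\|_{L^\infty}\|w\|_{H^1}$.

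Let $T_\lambda$ be $\Delta^{-1}\dv$ composed with the multiplier $1-\chi(4\xi/\lambda)$. Then $a_\lambda=\nabla\phi$ with $\phi=T_\lambda a_\lambda$. The operator $\lambda T_\lambda$ is dominated by the maximal operator, and $\nabla T_\lambda$ is bounded on $L^2$.

\textbf{The multiplier.} Let $\mathsf f(r)=\int_0^r\la r'\ra^{-3/2}dr'$, $r_i=|x-x_i|$ and $L=L_0/\lambda$, with $L_0$ a large constant. Put
\[
\mathsf X=\sum_i\mathsf f(r_i/L)\nabla r_i,\qquad \gamma=\sum_i\frac{\mathsf f(r_i/L)}{2r_i},\qquad \mathcal K=\int n_\lambda(\mathsf X\cdot a_\lambda+\gamma\phi).
\]
Then $|\mathsf X|\le C$, $|\nabla\mathsf X|+|\gamma|+L|\nabla\gamma|\le C\w_L$ and $|\Delta\gamma|\le C\w_L^3$. In particular $|\mathcal K|\le C\|w_\lambda\|_{L^2}^2$. The constant-coefficient part of the system contributes to $\frac m{c_0}\dot{\mathcal K}$ the amount
\[
\int a_\lambda\cdot\nabla\mathsf X\,a_\lambda+\big(\tfrac12\dv\mathsf X-\gamma\big)(n_\lambda^2-|a_\lambda|^2)-\tfrac12\phi^2\Delta\gamma
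\ \ge\ \int\w_L^{3/2}\big(cL^{1/2}|w_\lambda|^2-CL^{-3/2}\phi^2\big),
\]
because $\mathsf f(r)/r\ge\mathsf f'(r)$. By the weighted bound for $\lambda T_\lambda$, the last term is absorbed if $L_0$ is large. We also have
\[
\int\w^{3/2}|w_\lambda|^2\le C\int\w_L^{3/2}|w_\lambda|^2 .
\]
This is clear for $\lambda=1$. For $\lambda<1$, write $w_\lambda=k\star w_\lambda$ with a Schwartz kernel $k$ at scale $1/\lambda$, and use $|k|\star\w^{3/2}\le C\w_L^{3/2}$. So the contribution above is at least $c\lambda^{-1/2}\|\w^{3/4}w_\lambda\|_{L^2}^2$.

\textbf{The other terms.} We differentiate $\mathcal H=\|w_\lambda\|_{L^2}^2-c\mathcal K\simeq\|w_\lambda\|_{L^2}^2$. Since $\curl a_\lambda=0$, each term containing $b$ or $b_0$ can be integrated by parts so that the derivative falls on a coefficient, on $\phi$, or on $T_\lambda$. Thus $B_1$ contributes at most $C\|\w^{3/4}w_\lambda\|_{L^2}^2$, and $B_2$ contributes at most a multiple of the integrand of $\mathcal R^2$. The viscous terms that are quadratic in $\nabla w_\lambda$ have a nonpositive sum when $c$ is small, and the rest are again covered by $\mathcal R^2$. The motion of the centers contributes at most $C|\dot x|\|\w w_\lambda\|_{L^2}\|w_\lambda\|_{L^2}$. Gronwall's lemma therefore gives
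\[
\frac1{m\sqrt\lambda}\|w_\lambda\|_{LE}^2\le C\big(\|w\|_{LE}+\|f_1\|_{LE^*}\big)\|w_\lambda\|_{LE}+C\mathcal R^2 .
\]
Hence
\[
\|w_\lambda\|_{LE}\le Cm\lambda^{1/2}\big(\|w\|_{LE}+\|f_1\|_{LE^*}\big)+Cm^{1/2}\lambda^{1/4}\mathcal R .
\]
We sum over $\lambda$ and absorb $Cm\|w\|_{LE}$. The ordinary energy identity for $w$ then bounds $\|w\|_{L^\infty L^2}$.
\end{proof}

\begin{lemma}\label{damping}
Assume \eqref{prof}. Let $\omega=\Delta\psi\in C(I;L^2)$ have mean zero and support in $\bar B_2$, and suppose that
\[
\pt_t\omega+\Omega_i\pt_\vt\omega-\frac{W_i'}r\pt_\vt\psi=\pt_\vt f+f_1,
\]
with $f$ supported in $\bar B_1$. Then, with $C$ independent of $I$,
\[
\|\nabla\psi\|_{L^2_{t,y}}\le C\Big(\|\nabla f\|_{L^2_{t,y}}+\Big\|\int y\,\omega\Big\|_{L^2_t}\Big)+C|I|^{1/2}\big(\|\omega(t_0)\|_{L^2}+\|f_1\|_{L^1L^2}\big).
\]
\end{lemma}

\begin{proof}
\textbf{Reductions.} Subtract the solution of $(\pt_t+\Omega_i\pt_\vt)\omega^0=f_1$ with datum $\omega(t_0)$. It has mean zero and support in $\bar B_2$, so its velocity is bounded by the last term of the estimate, and its stream function can be put into $f$. We may thus assume that $f_1=0$ and $\omega(t_0)=0$. Then $\omega$ has no radial part and is supported in $\bar B_1$.

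The moment $\mathsf d=\int y\,\omega$ satisfies $\dot{\mathsf d}=\int y\,\pt_\vt f$, and $\nabla W$ is a steady solution of the homogeneous equation. Adding $\mathsf d\cdot\nabla W$ to $\omega$ changes $f$ by $r^{-1}W'\,\dot{\mathsf d}^\perp\cdot y$. So we may also assume that $\mathsf d=0$. We extend $f$ by zero to later times, which keeps $\mathsf d=0$.

Take the angular mode $\ell\ne0$ and the Laplace transform in time. In the variable $s=\log r$, and after dividing $f$ by $\alpha_i$, we obtain the Rayleigh equation
\begin{equation}\label{ray}
-\psi''+\ell^2\psi+\beta_1\Theta_c\psi=-\beta_2\Theta_cf,\qquad \Theta_c=\frac{\Omega_s}{\Omega-c},\quad \beta_1=\frac{W_s}{\Omega_s},\quad\beta_2=\frac{r^2}{\Omega_s},
\end{equation}
with $c\in\mathbb C\setminus\R$. By \eqref{prof}, $-\Omega_s\simeq r^2$ for $s\le1$, and $\beta_1,\beta_2$ are bounded there with all derivatives. Also $\beta_1=0$ for $s\ge0$, $\beta_1>0$ for $s<0$, and $\beta_1\to4$ as $s\to-\infty$. We shall produce a solution, holomorphic in $c$, with
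\begin{equation}\label{res}
\|\psi'\|_{L^2}+|\ell|\|\psi\|_{L^2}\le C\|f\|_{H^1(\R)}
\end{equation}
uniformly in $c$ and $\ell$. The lemma then follows from the Paley--Wiener and Plancherel theorems. By conjugation we may take $\operatorname{Im}c>0$. The symbols $\Omega(0)$ and $\Omega(1)$ still refer to the variable $r$.

On each unit interval in $s\le1$, a multiple of $\Omega$ is uniformly bi-Lipschitz. Hence, up to an additive constant, the primitive $\log(\Omega-c)$ of $\Theta_c$ is bounded in $L^2$ of that interval, uniformly in $c$. A partition of unity and an integration by parts give, for $\psi_1$ or $\beta$ supported in $s\le0$,
\begin{equation}\label{form}
\Big|\int\beta\Theta_c\psi_1\psi_2\Big|\le C\|\beta\|_{C^1}\sum_{\{j,k\}=\{1,2\}}\|\psi_j\|_{H^1}\|\psi_k\|_{H^1}^{1/2}\|\psi_k\|_{L^2}^{1/2}.
\end{equation}
Since $W=2\Omega+\Omega_s$, the function $\phi_c=r(\Omega-c)$ solves \eqref{ray} with $\ell=1$ and $f=0$. If $c$ is real and $\psi$ vanishes where $\phi_c$ does, it follows that
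\begin{equation}\label{gs}
\int|\psi'|^2+(\ell^2+\beta_1\Theta_c)|\psi|^2=\int\phi_c^2\,|(\psi/\phi_c)'|^2+(\ell^2-1)|\psi|^2 .
\end{equation}

\textbf{Case 1: $|\ell|\ge2$.} Let $\mathcal Q_c(\psi)=\int|\psi'|^2+(4+\beta_1\Theta_c)|\psi|^2$, so that $\operatorname{Im}\mathcal Q_c\le0$. We claim that there are $A_0,a_0>0$ with
\begin{equation}\label{sect}
\operatorname{Re}\mathcal Q_c(\psi)-A_0\operatorname{Im}\mathcal Q_c(\psi)\ge a_0\|\psi\|_{H^1}^2 .
\end{equation}
For $\psi\in C_c^\infty$, the left side is a bounded harmonic function of $c$, continuous up to the real axis. It is therefore enough to check its boundary values.

If $c\ge\Omega(0)$, then $\beta_1\Theta_c\ge0$. If $c\le\Omega(1)$, we use $\sup|\psi|^2\le\frac14\int(|\psi'|^2+4|\psi|^2)$ and the last condition in \eqref{prof}. Near $c=\Omega(1)$, $\log(\Omega-c)$ is continuous in $c$ with values in uniformly local $L^2$. By the proof of \eqref{form}, the bound thus persists for $c\le\Omega(1)+\eta_0$, for some $\eta_0>0$.

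In the remaining range $c=\Omega|_{s=s_c}$, with $\beta_1(s_c)$ bounded below, and
\[
-\operatorname{Im}\mathcal Q_c(\psi)=\pi\beta_1(s_c)|\psi(s_c)|^2 .
\]
Let $\psi_0=\psi-\psi(s_c)\chi(\cdot-s_c)$. By \eqref{gs}, $\mathcal Q_c(\psi_0)\ge3\|\psi_0\|_{L^2}^2$. By \eqref{form}, $\mathcal Q_c(\psi_0)\ge\frac12\|\psi_0\|_{H^1}^2-C\|\psi_0\|_{L^2}^2$. Combining these and using \eqref{form} once more, we get
\[
\operatorname{Re}\mathcal Q_c(\psi)\ge a_0\|\psi\|_{H^1}^2-C|\psi(s_c)|^2 .
\]
This proves \eqref{sect}. Adding $(\ell^2-4)\|\psi\|_{L^2}^2$, we obtain \eqref{res} from the Lax--Milgram lemma and \eqref{form}.

\textbf{Case 2: $|\ell|=1$.} This mode can be integrated explicitly, as in \cite{SmR}. Since $\mathsf d=0$, we have $\psi=0$ for $s\ge0$ and $\int e^{3s}f\,ds=0$. Equation \eqref{ray} says that $(\phi_c^2(\psi/\phi_c)')'=e^{3s}f$. Put
\[
g_1=\beta_2\int_{-\infty}^se^{3(s'-s)}f(s')\,ds',\qquad g_2=g_1'-g_1 .
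\]
Both vanish for $s\ge0$, and both are bounded in $H^1$ by $C\|f\|_{H^1}$. Two integrations and one integration by parts give
\[
\psi(s)=-g_1(s)-\int_s^0e^{s-s'}\big(1+k(s,s')\Theta_c(s')\big)g_2(s')\,ds',\qquad k(s,s')=\frac{\Omega|_s-\Omega|_{s'}}{\Omega_s(s')} .
\]
For $s\le s'\le0$, the function $k$ is bounded with its derivatives, and $k(s,s)=0$. So the only terms of $\psi$ and $\psi'$ that depend on $c$ have the form $\int_s^0\tilde k\,\Theta_cg_2\,ds'$, where $|\tilde k|+|\pt_{s'}\tilde k|\le Ce^{s-s'}$.

Use a partition of unity to split $g_2$ into pieces $g_{2,j}$, supported in unit intervals $J_j$. Let $\theta_j$ be the primitive of $\Theta_c$ that is bounded in $L^2(J_j)$. After an integration by parts, each such term is at most
\[
C\sum_j\Big(|\theta_j(s)g_{2,j}(s)|+e^{-\operatorname{dist}(s,J_j)}\|g_{2,j}\|_{H^1}\Big).
\]
Its $L^2$ norm is at most $C\|g_2\|_{H^1}$, which gives \eqref{res}.
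\end{proof}

\end{document}
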